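\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\LT}{LT}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\gr}{gr}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\let\phi=\varphi
\let\rho=\varrho

\begin{document}

\title[Order Ideals and Commuting Matrices]{Order Ideals and the Dimension of Commutative Matrix Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that $n$ commuting $d\times d$ matrices over any field generate an
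algebra of dimension at most $\kappa_n d$, where
$\kappa_n=\Gamma(n)/\Gamma(\frac{n+1}{2})^2$, and that no constant smaller
than $\kappa_n/2$ has this property. Thus Gerstenhaber's theorem on two
commuting matrices holds for any number of matrices up to a constant factor,
and the optimal factor has order $2^n/\sqrt n$. For three matrices the bound
is~$2d$. The proof distributes the number~$d$ over the terms of an order
ideal which is a basis of the algebra. It works for faithful modules over
arbitrary Artinian local rings. It also gives a bound in terms of the
dimension of the socle, which is optimal whenever this dimension is a square.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\begin{flushright}
{\it Thou hast ordered all things}\\
{\it in measure and number and weight.}\\
{\rm (Wisdom of Solomon)}
\end{flushright}

Border bases and commuting matrices are closely tied to each other. The
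border basis scheme of an order ideal is cut out by the commutators of $n$
multiplication matrices. Kreuzer and Robbiano~\cite{KR2} describe its
principal component by diagonalizing these matrices simultaneously. They ask
how large the families of border bases are, and whether the principal
component is all there is. In general it is not (see~\cite{Iar}), and one
would like to know which properties of diagonal matrices survive away from it.

The oldest question of this kind concerns a dimension. Let $K$ be a field,
and let $X_1,\dots,X_n\in\Mat_d(K)$ be commuting matrices. Their algebraic
relations form a 0-dimensional ideal in $P=K[x_1,\dots,x_n]$. Every order
ideal which supports a border basis of this ideal has
$$
\mu=\dim_K K[X_1,\dots,X_n]
$$
elements. For the multiplication matrices of a border basis we have $\mu=d$.
For limits of simultaneously diagonalizable tuples we have $\mu\le d$. How
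large can $\mu$ be in general?

Schur~\cite{Sch} showed in 1905 that $\mu\le\lfloor d^2/4\rfloor+1$, and this
is optimal if $n$ is not restricted. For $n=1$ the Cayley--Hamilton Theorem
gives $\mu\le d$. Gerstenhaber's theorem~\cite{Ger} says that the same holds
for $n=2$. It follows from the irreducibility of the variety of commuting
pairs, due to Motzkin and Taussky~\cite{MT}, and algebraic proofs were given
in~\cite{BH}, \cite{LL}, and~\cite{Wad}. For $n\ge4$ the inequality
$\mu\le d$ is false. For $n=3$ it is the well-known \emph{Gerstenhaber
problem}, which has been settled for small matrices and for special classes
of matrices (see for instance~\cite{HO}, \cite{RS}, and~\cite{Siv}). As soon
as $n\ge 3$ and $d$ is large, the variety of commuting $n$-tuples has
components besides the principal one (see~\cite{Gur} and~\cite{JS}), so the
geometric argument breaks down.

It is therefore natural to consider, as Bergman does in~\cite{Ber}, the
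supremum
$$
\gamma_n=\sup\ \frac{\dim_K K[X_1,\dots,X_n]}{d}
$$
over all $d\ge1$ and all commuting $n$-tuples in $\Mat_d(K)$. We have
$\gamma_1=\gamma_2=1$, and the Gerstenhaber problem asks whether
$\gamma_3=1$. We know of no earlier proof that $\gamma_n$ is finite for any
$n\ge3$. Our main result determines $\gamma_n$ up to a factor of two for
every~$n$.

\begin{theorem}\label{main}
For every field $K$ and every $n\ge1$ we have
$$
\frac{\kappa_n}{2}\;\le\;\gamma_n\;\le\;\kappa_n,
\qquad\text{where}\quad
\kappa_n=\frac{\Gamma(n)}{\Gamma(\frac{n+1}{2})^2}.
$$
In particular, three commuting $d\times d$ matrices generate an algebra of
dimension at most~$2d$.
\end{theorem}

For odd $n$, the number $\kappa_n$ is the central binomial coefficient
$\binom{n-1}{(n-1)/2}$. In general we have $\kappa_n\sim2^n/\sqrt{2\pi n}$,
so that $\gamma_n^{1/n}$ tends to~2. For $n\ge2$, the lower bound we actually
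prove is $\binom{n-2}{\lfloor(n-2)/2\rfloor}$. The first cases read
$$
1\le\gamma_3\le2,\qquad 2\le\gamma_4\le\tfrac{32}{3\pi}<3.4,\qquad
3\le\gamma_5\le6.
$$
We do not decide whether $\gamma_3=1$. Remark~\ref{limits} explains why this
requires a further idea.

\smallskip
The paper is organized as follows. In Section~\ref{sec:series} we consider a
faithful module $M$ over an Artinian local ring~$A$. We call an ideal $I$
\emph{light} if all quotients of $IM$ which come from quotients of $I$ are
short (see Definition~\ref{deflight}). The central observation is that two
sufficiently light ideals annihilate each other (see Lemma~\ref{product}). It
allows us to distribute the length of $M$ over a composition series of $A$ in
such a way that two weights have product at least~1 whenever the
corresponding ideals have a non-zero product (see Theorem~\ref{weights}).

Three older ideas are related to this step. The filtration we use is of
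Harder--Narasimhan type (cf.~\cite{HN}). Choosing a subobject of minimal
expansion is also the device behind Petridis's proof~\cite{Pet} of
Pl\"unnecke's inequalities. Finally, Lemma~\ref{product} was suggested by the
classical maximal rank argument for spaces of operators (cf.~\cite{Ami}
and~\cite{BS}), as explained in Remark~\ref{generic}.

In Section~\ref{sec:order} we pass to leading terms and obtain weights $w(t)$
on an order ideal $\OO$ such that $w(t)w(t')\ge1$ whenever $tt'\in\OO$.
Integration along rays shows that their average is at least $1/\kappa_n$ (see
Proposition~\ref{average}). This yields the upper bound, for all Artinian
local rings of embedding dimension at most $n$, whether or not they contain a
field (see Theorem~\ref{upper}).

In Section~\ref{sec:segre} we construct explicit commuting matrices from
Segre rings and prove the lower bound (see Theorem~\ref{lower}). For the
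truncated Segre rings of $\mathbb P^a\times\mathbb P^a$, the weights give the
least dimension of a faithful module exactly (see Corollary~\ref{exact}).

In Section~\ref{sec:socle} we replace the embedding dimension by the
dimension $\tau$ of the socle. Gulliksen~\cite{Gul} proved
$\ell(A)\le\ell(M)$ for $\tau\le3$. We show that
$\ell(A)\le\frac{\tau+1}{2\sqrt\tau}\,\ell(M)$ holds for all $\tau$, and that
this is optimal when $\tau$ is a square (see Theorem~\ref{socle}). Schur's
bound is a consequence.

\smallskip
All rings are commutative and have an identity, all modules are finitely
generated, and $\ell$ denotes length. For term orderings and leading term
ideals our reference is~\cite{KR1}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weights on a Composition Series}\label{sec:series}

Let $(A,\mm)$ be an Artinian local ring with residue field $k$, and let $M$
be a faithful $A$-module, i.e.\ a module with $\Ann_A(M)=0$. We want to
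compare $\ell(A)$ to $\ell(M)$, and we do so by comparing $\ell(I)$ to
$\ell(IM)$ for all ideals $I$ at the same time.

\begin{definition}\label{deflight}
Let $\alpha>0$ be a real number. An ideal $I\subseteq A$ is called
{\bf $\alpha$-light} if
$$
\ell(IM/I'M)\;\le\;\alpha\cdot\ell(I/I')
$$
holds for every ideal $I'\subseteq I$.
\end{definition}

Let $E$ be the injective hull of $k$. We need two standard facts from Matlis
duality (see~\cite{BrH}, Section~3.2). For every $A$-module $N$ we have
$\ell(\Hom_A(N,E))=\ell(N)$, and for every non-zero $v\in N$ there exists an
$A$-linear map $N\to E$ which does not vanish at~$v$.

\begin{lemma}\label{product}
Let $I$ be an $\alpha$-light ideal and $J$ a $\beta$-light ideal. If
$IJ\ne0$, then $\alpha\beta\ge1$.
\end{lemma}

\begin{proof}
Since $M$ is faithful, we have $IJM\ne0$. Choose an $A$-linear map
$\phi:M\to E$ such that $\phi(IJM)\ne0$, and form the ideals
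$$
I'=\{a\in I\mid\phi(aJM)=0\}\qquad\text{and}\qquad
J'=\{b\in J\mid\phi(bIM)=0\}.
$$
For $b\in J$, the map $IM\to E$ given by $v\mapsto\phi(bv)$ vanishes on
$I'M$. It vanishes identically if and only if $b\in J'$. Thus we get an
injective $A$-linear map
$$
J/J'\;\longrightarrow\;\Hom_A(IM/I'M,\,E),
$$
and consequently
$$
\ell(J/J')\;\le\;\ell(IM/I'M)\;\le\;\alpha\cdot\ell(I/I').
$$
The definitions of $I'$ and $J'$ are symmetric, so we also have
$\ell(I/I')\le\beta\cdot\ell(J/J')$. Hence
$\ell(I/I')\le\alpha\beta\cdot\ell(I/I')$. By the choice of $\phi$ we have
$I'\ne I$, and the claim follows.
\end{proof}

The next proposition provides a supply of light ideals.

\begin{proposition}\label{chain}
There exist ideals $0=J_0\subsetneq J_1\subsetneq\dots\subsetneq J_s=A$ such
that the numbers
$$
\lambda_i=\frac{\ell(J_iM/J_{i-1}M)}{\ell(J_i/J_{i-1})}\qquad(i=1,\dots,s)
$$
have the following properties.
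\begin{enumerate}
\item[(a)] We have $0<\lambda_1\le\lambda_2\le\dots\le\lambda_s$.
\item[(b)] For $i=1,\dots,s$, the ideal $J_i$ is $\lambda_i$-light.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $J_{i-1}\ne A$ has been constructed. On the ideals
$J\supsetneq J_{i-1}$, the ratio $\ell(JM/J_{i-1}M)/\ell(J/J_{i-1})$ takes
only finitely many values. Let $J_i$ be an ideal for which it is minimal.
Then
\begin{equation}\label{minimal}
\ell(JM/J_{i-1}M)\;\ge\;\lambda_i\cdot\ell(J/J_{i-1})
\qquad\text{for all ideals } J\supseteq J_{i-1},
\end{equation}
with equality for $J=J_i$. After finitely many steps we reach~$A$.

Now we prove~(a). We have $\lambda_1>0$ because $M$ is faithful. If we apply
\eqref{minimal} to $J=J_{i+1}$ and subtract the equality for $J=J_i$, we get
$\lambda_{i+1}\ge\lambda_i$.

To prove~(b), we use induction on $i$. The ideal $J_{i-1}$ is
$\lambda_i$-light. For $i=1$ this is trivial, and for $i>1$ it follows from
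the inductive hypothesis and~(a). Let $J'\subseteq J_i$ be an ideal, and let
$J=J'+J_{i-1}$. By subtracting \eqref{minimal} from the equality for $J_i$,
we find
\begin{equation}\label{top}
\ell(J_iM/JM)\;\le\;\lambda_i\cdot\ell(J_i/J).
\end{equation}
The module $JM/J'M$ is a quotient of $J_{i-1}M/(J'\cap J_{i-1})M$. Therefore
\begin{equation}\label{bottom}
\ell(JM/J'M)\;\le\;\lambda_i\cdot\ell\bigl(J_{i-1}/(J'\cap J_{i-1})\bigr)
\;=\;\lambda_i\cdot\ell(J/J').
\end{equation}
The sum of \eqref{top} and \eqref{bottom} is the required inequality
$\ell(J_iM/J'M)\le\lambda_i\cdot\ell(J_i/J')$.
\end{proof}

All upper bounds in this paper are derived from the following theorem.

\begin{theorem}\label{weights}
{\rm (The Weights of a Faithful Module)}\\
Let $M$ be a faithful module over an Artinian local ring $A$ of length $\mu$.
Then there exist a composition series
$A=I_0\supset I_1\supset\dots\supset I_\mu=0$ and positive rational numbers
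$w_1,\dots,w_\mu$ with the following properties.
\begin{enumerate}
\item[(a)] We have $w_1+\dots+w_\mu=\ell(M)$.
\item[(b)] If $i,j\in\{1,\dots,\mu\}$ satisfy $I_{i-1}I_{j-1}\ne0$, then
$w_iw_j\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
We refine the chain of Proposition~\ref{chain} to a composition series. For
every $i$ there is a unique index $c(i)$ such that
$J_{c(i)-1}\subseteq I_i\subset I_{i-1}\subseteq J_{c(i)}$, and we let
$w_i=\lambda_{c(i)}$. The index $c$ occurs $\ell(J_c/J_{c-1})$ times. Hence
the sum of the weights is $\sum_c\ell(J_cM/J_{c-1}M)=\ell(M)$, which
proves~(a). If $I_{i-1}I_{j-1}\ne0$, then $J_{c(i)}J_{c(j)}\ne0$. Thus~(b)
follows from Proposition~\ref{chain}.b and Lemma~\ref{product}.
\end{proof}

Let us look at the standard counterexample to the inequality
$\ell(A)\le\ell(M)$.

\begin{example}\label{schur}
Let $c\ge1$, let $M=K^{2c}$, and let $A\subset\Mat_{2c}(K)$ consist of all
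block matrices
$$
\begin{pmatrix}a\cdot{\rm Id}_c&B\\0&a\cdot{\rm Id}_c\end{pmatrix}
\qquad\text{with } a\in K \text{ and } B\in\Mat_c(K).
$$
Then $\ell(A)=c^2+1$. An ideal $J\subseteq\mm$ is a space of $c\times c$
matrices with columns in $JM$, so that $\ell(J)\le c\cdot\ell(JM)$. Equality
holds for $J=\mm$. Hence we can use the chain $0\subset\mm\subset A$ in
Proposition~\ref{chain}. The weights are $w_1=c$ and $w_i=1/c$ for $i\ge2$.
Notice that $w_1w_i=1$ for all $i\ge2$.
\end{example}

\begin{remark}\label{generic}
Suppose that $A$ is a subalgebra of $\Mat_d(K)$, where $K$ is infinite, and
that $M=K^d$. Choose $v\in M$ such that $\dim_K(Av)$ is maximal, and let
$J=\Ann_A(v)$. For $v'\in M$ and $c\in K$, the rank of the map
$a\mapsto a(v+cv')$ is at most $\dim_K(Av)$. The maximal rank argument
deduces from this that $Jv'\subseteq Av$. Since $A$ is commutative, it
follows that $J^2=0$. So $A$ contains an ideal of square zero and codimension
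at most~$d$. Theorem~\ref{weights} can be viewed as a refinement of this
observation which involves a whole chain of ideals and needs no base field.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weights on an Order Ideal}\label{sec:order}

Now the number of generators comes into play. We keep the setting of the
preceding section and assume that $\mm$ is generated by $n\ge1$ elements. Let
$\mathbb T^n$ be the monoid of terms in $x_1,\dots,x_n$. An {\bf order ideal}
is a non-empty finite subset of $\mathbb T^n$ which contains all divisors of
its elements.

\begin{definition}
Let $\OO$ be an order ideal. A map $w:\OO\to\mathbb R_{>0}$ is called an
{\bf admissible weighting} if $w(t)\,w(t')\ge1$ for all terms $t,t'$ such
that $tt'\in\OO$. The number $|w|=\sum_{t\in\OO}w(t)$ is called its
{\bf total weight}.
\end{definition}

\begin{notation}
We fix a term ordering $\sigma$ and $n$ generators of $\mm$. The generators
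define a surjection from $k[x_1,\dots,x_n]$ to the associated graded ring
$\gr_\mm(A)$. For an ideal $I\subseteq A$, we let
$I^*\subseteq k[x_1,\dots,x_n]$ be the preimage of the ideal of initial forms
$$
\bigoplus_{j\ge0}\;\bigl((I\cap\mm^j)+\mm^{j+1}\bigr)/\mm^{j+1}
\;\subseteq\;\gr_\mm(A).
$$
Moreover, we let $\OO(I)$ be the set of all terms which are not contained in
$\LT_\sigma(I^*)$, and we write $\OO_A=\OO(0)$.
\end{notation}

We have $k[x_1,\dots,x_n]/I^*\cong\gr_\mm(A/I)$. So Macaulay's Basis Theorem
(see~\cite{KR1}, Theorem~1.5.7) gives $\#\OO(I)=\ell(A/I)$. In particular,
$\OO_A$ is an order ideal with $\ell(A)$ elements. The definition also shows
that $I^*J^*\subseteq(IJ)^*$, and hence
\begin{equation}\label{LTproduct}
\LT_\sigma(I^*)\cdot\LT_\sigma(J^*)\;\subseteq\;\LT_\sigma((IJ)^*).
\end{equation}

\begin{proposition}\label{transfer}
Let $I_0,\dots,I_\mu$ and $w_1,\dots,w_\mu$ be as in Theorem~\ref{weights}.
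\begin{enumerate}
\item[(a)] We can write $\OO_A=\{t_1,\dots,t_\mu\}$ in such a way that
$t_i\in\LT_\sigma(I_{i-1}^*)$ for $i=1,\dots,\mu$.
\item[(b)] By letting $w(t_i)=w_i$, we get an admissible weighting of $\OO_A$
of total weight~$\ell(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\emptyset=\OO(I_0)\subseteq\OO(I_1)\subseteq\dots\subseteq
\OO(I_\mu)=\OO_A$ and $\#\OO(I_i)=i$. To get~(a), we let $t_i$ be the unique
term in $\OO(I_i)\setminus\OO(I_{i-1})$.

Next we show~(b). By~(a) and \eqref{LTproduct}, the term $t_it_j$ is not
contained in $\OO(I_{i-1}I_{j-1})$. If it is contained in $\OO_A=\OO(0)$, we
must therefore have $I_{i-1}I_{j-1}\ne0$. Now the claim follows from
Theorem~\ref{weights}.
\end{proof}

We are left with a combinatorial question: how small can the total weight of
an admissible weighting be? The constant $\kappa_n$ enters through Euler's
beta integral
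\begin{equation}\label{beta}
\int_0^\rho\bigl(s(\rho-s)\bigr)^{(n-1)/2}\,ds
\;=\;\frac{\Gamma(\frac{n+1}{2})^2}{\Gamma(n+1)}\,\rho^n
\;=\;\frac{1}{\kappa_n}\cdot\frac{\rho^n}{n}.
\end{equation}

\begin{proposition}\label{average}
Every admissible weighting $w$ of an order ideal $\OO\subset\mathbb T^n$
satisfies $\#\OO\le\kappa_n\,|w|$.
\end{proposition}

\begin{proof}
For $u\in\mathbb R_{\ge0}^n$, let
$t(u)=x_1^{\lfloor u_1\rfloor}\cdots x_n^{\lfloor u_n\rfloor}$. We define
$$
\Omega=\{u\in\mathbb R_{\ge0}^n\mid t(u)\in\OO\}
\qquad\text{and}\qquad W(u)=w(t(u))\quad\text{for }u\in\Omega.
$$
The set $\Omega$ is a disjoint union of $\#\OO$ half-open unit cubes, and
$\int_\Omega W=|w|$. For all $u,v\in\mathbb R^n_{\ge0}$, the term $t(u)t(v)$
divides $t(u+v)$. Consequently,
\begin{equation}\label{continuous}
u+v\in\Omega\qquad\text{implies}\qquad u,v\in\Omega
\quad\text{and}\quad W(u)W(v)\ge1.
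\end{equation}

Let $\theta\in\mathbb R^n_{\ge0}$ be a unit vector. By~\eqref{continuous},
the numbers $s\ge0$ with $s\theta\in\Omega$ form an interval starting at~0.
Let $\rho(\theta)$ be its length, and let $0<\rho<\rho(\theta)$. For
$0\le s\le\rho$ we have $W(s\theta)\,W((\rho-s)\theta)\ge1$, again
by~\eqref{continuous}. Using the substitution $s\mapsto\rho-s$ and the
inequality between the arithmetic and the geometric mean, we obtain
\begin{align*}
\int_0^\rho W(s\theta)\,s^{n-1}\,ds
&=\frac12\int_0^\rho\Bigl(W(s\theta)\,s^{n-1}
 +W\bigl((\rho-s)\theta\bigr)(\rho-s)^{n-1}\Bigr)\,ds\\
&\ge\int_0^\rho\bigl(s(\rho-s)\bigr)^{(n-1)/2}\,ds.
\end{align*}
We apply \eqref{beta} and let $\rho$ tend to $\rho(\theta)$. The result is
$$
\int_0^{\rho(\theta)}W(s\theta)\,s^{n-1}\,ds\;\ge\;
\frac1{\kappa_n}\int_0^{\rho(\theta)}s^{n-1}\,ds.
$$
Finally, we integrate over $\theta$. By the formula for polar coordinates,
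the left-hand side becomes $\int_\Omega W=|w|$, and the right-hand side
becomes ${\rm vol}(\Omega)/\kappa_n=\#\OO/\kappa_n$.
\end{proof}

At this point the upper bound in Theorem~\ref{main} follows quickly.

\begin{theorem}\label{upper}
{\rm (The Linear Bound)}
\begin{enumerate}
\item[(a)] Let $R$ be a Noetherian local ring whose maximal ideal is
generated by $n\ge1$ elements. Then every $R$-module $M$ of finite length
satisfies
$$
\ell(R/\Ann_R(M))\;\le\;\kappa_n\cdot\ell(M).
$$
\item[(b)] Let $K$ be a field, and let $X_1,\dots,X_n\in\Mat_d(K)$ be
commuting matrices. Then we have
$\dim_K K[X_1,\dots,X_n]\le\kappa_n\,d$.
\end{enumerate}
\end{theorem}

\begin{proof}
In~(a) we may assume $M\ne0$. Then $A=R/\Ann_R(M)$ is an Artinian local ring
and $M$ is a faithful $A$-module. Propositions~\ref{transfer}
and~\ref{average} yield $\ell(A)=\#\OO_A\le\kappa_n\,\ell(M)$.

It remains to prove~(b). The dimension of $A=K[X_1,\dots,X_n]$ does not change
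if we extend the base field, so we may assume that $K$ is algebraically
closed. Then $A$ is a product of local algebras $A_1,\dots,A_r$ with residue
field $K$. Accordingly, we have $K^d=M_1\oplus\dots\oplus M_r$, where $M_i$
is a faithful $A_i$-module. The maximal ideal of $A_i$ is generated by the
images of $X_1-c_{i1},\dots,X_n-c_{in}$ for suitable $c_{ij}\in K$. Thus~(a)
gives $\dim_K A_i\le\kappa_n\dim_K M_i$, and we sum over~$i$.
\end{proof}

One consequence is a version of the Cayley--Hamilton Theorem for several
matrices.

\begin{corollary}
Any $n$ commuting matrices $X_1,\dots,X_n\in\Mat_d(K)$ satisfy a non-zero
polynomial of degree at most $(n!\,\kappa_n\,d)^{1/n}$.
\end{corollary}

\begin{proof}
Let $e$ be the integer part of this number. There are
$\binom{e+n}{n}\ge(e+1)^n/n!>\kappa_nd$ terms of degree at most $e$. By the
theorem, their values at $(X_1,\dots,X_n)$ are linearly dependent.
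\end{proof}

For the diagonal matrices given by $d$ general points of $\mathbb A^n$, the
least degree of a relation is asymptotic to $(n!\,d)^{1/n}$. So the corollary
is optimal up to the factor $\kappa_n^{1/n}$, which is smaller than~2
by~\eqref{ratio} below.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Small Faithful Modules over Segre Rings}\label{sec:segre}

Equality in the proof of Proposition~\ref{average} would require the weight
at distance $s$ from the origin to be $((\rho-s)/s)^{(n-1)/2}$. This suggests
looking for graded modules whose Hilbert function is the product of an
increasing and a decreasing polynomial. There is a natural family of such
modules, which extends Example~\ref{schur}.

\begin{definition}
Let $a,b,p\ge1$, let $U=K[u_0,\dots,u_a]$ and $V=K[v_0,\dots,v_b]$, and let
$V_j^\vee$ be the dual of the vector space~$V_j$.
\begin{enumerate}
\item[(a)] The {\bf Segre ring} $S=\bigoplus_{j\ge0}U_j\otimes V_j$ is the
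subring of $U\otimes V$ generated by the products $u_iv_k$, to which we give
degree~1. We let $A_p=S/S_{>p}$.
\item[(b)] We let $M_p=\bigoplus_{j=0}^p\,U_j\otimes V_{p-j}^\vee$. It is an
$A_p$-module, where $f\otimes g\in S_i$ acts on the first factor by
multiplication by $f$, and on the second factor by the transpose of
multiplication by~$g$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{segre}
The $A_p$-module $M_p$ is faithful, and
$\dim_K M_p=\binom{p+a+b+1}{a+b+1}$.
\end{proposition}

\begin{proof}
The module is graded, so its annihilator is homogeneous. Let $j\le p$, and
suppose that $f\in S_j$ annihilates $U_0\otimes V_p^\vee$. We write
$f=\sum_t t\otimes g_t$, where $t$ runs through the terms of $U_j$ and
$g_t\in V_j$. Then the transpose of the multiplication map
$g_t:V_{p-j}\to V_p$ is zero for every $t$. Hence $g_t=0$ for every $t$, and
$f=0$.

The dimension of $M_p$ is $\sum_{j=0}^p\binom{j+a}{a}\binom{p-j+b}{b}$. This
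is the coefficient of $z^p$ in $(1-z)^{-a-1}(1-z)^{-b-1}$, and the formula
follows.
\end{proof}

The algebra $A_p$ needs $(a+1)(b+1)$ generators. However, for large $p$,
almost all of it is generated by $a+b+2$ elements. Geometrically, these
elements project $\mathbb P^a\times\mathbb P^b$ birationally onto a
hypersurface.

\begin{lemma}\label{projection}
Let $e=\binom{a+b}{a}$. In $S_1$, consider the elements $y=u_0v_1$ and
$z_m=\sum_{i+k=m}u_iv_k$ for $m=0,\dots,a+b$. Then the products
$$
z_0^{\alpha_0}\cdots z_{a+b}^{\alpha_{a+b}}\,y^\beta\qquad
\text{with } \alpha_0,\dots,\alpha_{a+b}\ge0 \text{ and } 0\le\beta<e
$$
are $K$-linearly independent.
\end{lemma}

\begin{proof}
Let $c,\xi_1,\dots,\xi_{a+b}$ be new indeterminates. We define a $K$-algebra
homomorphism $\psi:U\otimes V\to K[c,\xi_1,\dots,\xi_{a+b}]$ by comparing the
coefficients of the powers of $T$ in
$$
\sum_{i=0}^a\psi(u_i)\,T^i=c\prod_{i=1}^a(1+\xi_iT)
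\qquad\text{and}\qquad
\sum_{k=0}^b\psi(v_k)\,T^k=\prod_{i=a+1}^{a+b}(1+\xi_iT).
$$
Then $\psi(z_m)=c\,s_m$, where $s_m$ is the $m^{\rm th}$ elementary symmetric
polynomial in $\xi_1,\dots,\xi_{a+b}$ and $s_0=1$. Moreover, we have
$\psi(y)=c\,(\xi_{a+1}+\dots+\xi_{a+b})$.

Suppose that $\sum_{\beta<e}f_\beta(z_0,\dots,z_{a+b})\,y^\beta=0$ for some
polynomials $f_\beta$. Then $\psi(y)$ is a root of
$$
F(Y)=\sum_{\beta<e}f_\beta(c,cs_1,\dots,cs_{a+b})\,Y^\beta.
$$
The coefficients of $F$ are symmetric in the $\xi_i$. Therefore
$c\sum_{i\in B}\xi_i$ is a root of $F$ for every subset
$B\subseteq\{1,\dots,a+b\}$ with $b$ elements. These are $e$ distinct roots
in an integral domain, whence $F=0$. Since $c,cs_1,\dots,cs_{a+b}$ are
algebraically independent, we get $f_\beta=0$ for all~$\beta$.
\end{proof}

The following theorem, together with Theorem~\ref{upper}, completes the proof
of Theorem~\ref{main}. (For $n=1$ we have $\gamma_1=\kappa_1=1$.)

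\begin{theorem}\label{lower}
{\rm (Commuting Matrices Which Generate Large Algebras)}\\
For every field $K$ and every $n\ge2$ we have
$$
\gamma_n\;\ge\;\binom{n-2}{\lfloor(n-2)/2\rfloor}\;\ge\;\frac{\kappa_n}{2}.
$$
\end{theorem}

\begin{proof}
For $n\le3$, the first inequality is the trivial bound $\gamma_n\ge1$. Let
$n\ge4$, let $a=\lfloor(n-2)/2\rfloor$, let $b=n-2-a$, and let
$p\ge e=\binom{a+b}{a}$. The $n$ elements $z_0,\dots,z_{a+b},y$ act on $M_p$
by commuting matrices of size $d=\binom{p+n-1}{n-1}$. Those products in
Lemma~\ref{projection} which have degree at most $p$ are linearly independent
in $A_p$. By Proposition~\ref{segre}, so are the corresponding matrices.
Hence
$$
\gamma_n\;\ge\;\binom{p+n-1}{n-1}^{-1}\;
\sum_{\beta=0}^{e-1}\binom{p-\beta+n-1}{n-1}.
$$
As $p\to\infty$, the right-hand side tends to~$e$.

Now we prove the second inequality. If $n=2a+3$, we have
$\binom{2a+1}{a}=\frac12\binom{2a+2}{a+1}=\kappa_n/2$. If $n=2a+2$, we have
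$\binom{2a}{a}=\kappa_{n-1}$. In this case we use the logarithmic convexity
of the gamma function, which gives
\begin{equation}\label{ratio}
\frac{\kappa_n}{\kappa_{n-1}}
\;=\;\frac{(n-1)\,\Gamma(\frac n2)^2}{\Gamma(\frac{n+1}2)^2}
\;=\;\frac{2\,\Gamma(\frac n2)^2}{\Gamma(\frac{n-1}2)\,\Gamma(\frac{n+1}2)}
\;\le\;2
\end{equation}
for every $n\ge2$.
\end{proof}

\begin{example}
Let $a=b=1$. Then $A_p$ itself is generated by four elements. We obtain four
commuting matrices with
$$
d=\tfrac16\,(p+1)(p+2)(p+3)\qquad\text{and}\qquad
\mu=\sum_{j=0}^p(j+1)^2=\tfrac16\,(p+1)(p+2)(2p+3).
$$
For $p=1$ this is the classical example $(d,\mu)=(4,5)$. The next cases are
$(10,14)$ and $(20,30)$, and the ratio $\mu/d=(2p+3)/(p+3)$ tends to~2.
\end{example}

For $a=b$, the modules $M_p$ cannot be improved. To see this, we apply the
weights to truncations of graded domains. Notice that the module in the next
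proposition need not be graded.

\begin{proposition}\label{domain}
Let $R$ be a standard graded $K$-algebra which is an integral domain, let
$h_j=\dim_K R_j$, and let $p\ge1$. Then every faithful module $M$ over
$A=R/R_{>p}$ satisfies
$$
\dim_K M\;\ge\;\sum_{j=0}^p\sqrt{h_j\,h_{p-j}}\,.
$$
\end{proposition}

\begin{proof}
We may assume $R\ne K$, so that $h_j>0$ for all $j\ge0$. We use the notation
of Proposition~\ref{transfer}. Since $\gr_\mm(A)=A$, exactly $h_j$ of the
terms $t_i$ have degree $j$, for $j=0,\dots,p$. There is a homogeneous
polynomial in $I_{i-1}^*$ with leading term $t_i$. Its image in $\gr_\mm(A)$
is non-zero because $t_i\in\OO_A$. Thus $I_{i-1}$ contains an element whose
lowest homogeneous component has degree $\deg(t_i)$. As $R$ is a domain, it
follows that $I_{i-1}I_{i'-1}\ne0$ whenever $\deg(t_i)+\deg(t_{i'})\le p$.

Let $m_j$ be the smallest weight of a term of degree $j$. By
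Theorem~\ref{weights}, we have $m_jm_{p-j}\ge1$ and
$$
\dim_K M\;\ge\;\sum_{j=0}^p h_jm_j
\;=\;\frac12\sum_{j=0}^p\,(h_jm_j+h_{p-j}m_{p-j})
\;\ge\;\sum_{j=0}^p\sqrt{h_j\,h_{p-j}}\,,
$$
as claimed.
\end{proof}

\begin{corollary}\label{exact}
For $a=b$, the least dimension of a faithful $A_p$-module is
$\binom{p+2a+1}{2a+1}$.
\end{corollary}

\begin{proof}
Here $h_j=\binom{j+a}{a}^2$. So the bound of the proposition is
$\sum_j\binom{j+a}{a}\binom{p-j+a}{a}=\dim_K M_p$.
\end{proof}

\begin{remark}\label{limits}
Let us locate the factor two which separates our bounds. If the ring $R$ in
Proposition~\ref{domain} has Krull dimension $\delta\ge1$, then $h_j$ is
asymptotic to a multiple of $j^{\delta-1}$. By~\eqref{beta}, the quotient of
$\sum_{j\le p}h_j$ by $\sum_{j\le p}\sqrt{h_jh_{p-j}}$ tends to
$\kappa_\delta$. For odd $\delta\ge3$, the corollary shows that this constant
is attained in the limit. However, our construction needs $\delta+1$ matrices
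to realize a ring of dimension~$\delta$.

On the other side, Proposition~\ref{average} is optimal. Let $\OO$ be the set
of all terms of degree at most $p$, and let $h_j=\binom{j+n-1}{n-1}$. If we
give the terms of degree $j$ the weight $\sqrt{h_{p-j}/h_j}$, we obtain an
admissible weighting for which $\#\OO/|w|$ tends to $\kappa_n$. Hence a
smaller upper bound would have to use the fact that not every admissible
weighting comes from a module. This is already visible for $n=2$, where
$\kappa_2=4/\pi$ and $\gamma_2=1$.

It is natural to ask whether $\gamma_n=\binom{n-2}{\lfloor(n-2)/2\rfloor}$
for all $n\ge2$. The case $n=2$ of this formula is Gerstenhaber's theorem,
and the case $n=3$ is the Gerstenhaber problem.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Bound in Terms of the Socle}\label{sec:socle}

Theorem~\ref{weights} can be applied whenever we have a criterion for a
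product of two ideals to be non-zero. So far we have used leading terms.
Another criterion comes from the socle $\Soc(A)=(0:\mm)$, and it does not
involve the number of generators.

\begin{theorem}\label{socle}
{\rm (The Socle Bound)}\\
Let $A$ be an Artinian local ring, and let $\tau=\ell(\Soc(A))$. Then every
faithful $A$-module $M$ satisfies
$$
\ell(A)\;\le\;\frac{\tau+1}{2\sqrt\tau}\cdot\ell(M).
$$
For every square $\tau$ there is a pair $(A,M)$ for which equality holds.
\end{theorem}

\begin{proof}
We use the notation of Theorem~\ref{weights}. The functor $\Hom_A(-,A)$ is
left exact and sends $k$ to $\Soc(A)$. By induction on the length we get
$$
\ell(0:I)\;=\;\ell(\Hom_A(A/I,A))\;\le\;\tau\cdot\ell(A/I)
$$
for every ideal $I$. If $I_{i-1}I_{j-1}=0$, this yields
$\mu-(j-1)=\ell(I_{j-1})\le\tau\,(i-1)$. Hence we have $w_iw_j\ge1$ whenever
$\tau\,(i-1)+(j-1)<\mu$.

For $0\le s<\mu$, let $W(s)=w_{\lfloor s\rfloor+1}$. By what we have just
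shown, $W(s)W(s')\ge1$ holds for all $s,s'\ge0$ with $\tau s+s'<\mu$. Let
$0<\rho<\mu$. When $s$ runs from 0 to $\rho/(\tau+1)$, the number
$\rho-\tau s$ runs from $\rho$ down to $\rho/(\tau+1)$. Therefore
$$
\ell(M)\;\ge\;\int_0^\rho W(s)\,ds
\;=\;\int_0^{\rho/(\tau+1)}\bigl(W(s)+\tau\,W(\rho-\tau s)\bigr)\,ds
\;\ge\;\frac{2\sqrt\tau}{\tau+1}\,\rho.
$$
Letting $\rho$ tend to $\mu=\ell(A)$, we obtain the inequality.

In Example~\ref{schur} we have $\tau=c^2$, $\ell(A)=c^2+1$, and $\ell(M)=2c$,
so that equality holds there.
\end{proof}

We finish by returning to the bound with which we started.

\begin{remark}
Suppose that $A$ is not a field, and let $d=\ell(M)$. Since $M$ is faithful,
the socle of $A$ embeds into $\Hom_A(M/\mm M,\,\mm M)$. Thus we have
$\tau\le\ell(M/\mm M)\cdot\ell(\mm M)\le d^2/4$. The function
$(\tau+1)/(2\sqrt\tau)$ is increasing for $\tau\ge1$, and
Theorem~\ref{socle} yields $\ell(A)\le d^2/4+1$. This is Schur's bound, in
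the version for Artinian local rings given by Cowsik~\cite{Cow}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
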